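\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{theo}{Theorem}
\numberwithin{equation}{section}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathsf{M}}

\begin{document}

\title[Monotone triangles and GUE corners]{The GUE corners process in the six-vertex model on general domains, for all $\Delta<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, near a domain-wall side of an otherwise arbitrary domain, the six-vertex model converges to the GUE corners process for all weights with $\Delta<1$. This proves a conjecture of Gorin and Nicoletti for such sides in the whole predicted range of weights, including those for which the FKG lattice condition fails. The proof rests on Fischer's operator formula for monotone triangles.
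\end{abstract}

\maketitle

\section{Introduction}

A {\it monotone triangle} is an array $(\lambda^i_j)_{1\le j\le i\le n}$ of integers whose rows $\lambda^i$ increase strictly and satisfy $\lambda^{i+1}_j\le\lambda^i_j\le\lambda^{i+1}_{j+1}$. Here is one with bottom row $(1,4,7,8)$.
$$
\begin{array}{ccccccc}
&&&5&&&\\ &&3&&6&&\\ &3&&4&&8&\\ 1&&4&&7&&8
\end{array}
$$
Fischer \cite{F} discovered that the number of monotone triangles with bottom row $k=(k_1,\ldots,k_n)$ is obtained by applying one operator $\id-E_{k_p}+E_{k_p}E_{k_q}$ for each pair $p<q$ to
$$
D(k)=\prod_{1\le i<j\le n}\frac{k_j-k_i}{j-i},
$$
where $E_{k_p}$ replaces $k_p$ by $k_p+1$. We apply this idea to a problem in statistical mechanics.

A {\it domain} is a finite set $\Omega\subseteq\mathbb{Z}^2$ such that the closed unit squares centred at its points form a topological disc. We use matrix coordinates. A {\it six-vertex configuration} declares each edge incident with $\Omega$ occupied or vacant, in such a way that every vertex of $\Omega$ has as many occupied edges on its top and left as on its bottom and right. Thus a vertex is {\it empty} or {\it full} (weight $a$), {\it horizontal} or {\it vertical} (weight $b$), or a {\it left-bottom} or {\it top-right} turn (weight $c$). We prescribe the states of the boundary edges, i.e.\ of the edges leaving $\Omega$, and choose a configuration with probability proportional to the product of its vertex weights. The phase of the model is governed by
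$$
\Delta=\frac{a^2+b^2-c^2}{2ab}.
$$
We say that $\Omega$ has an {\it $(N,L)$-cap} if it contains the rectangle with rows $1,\ldots,N$ and columns $1,\ldots,L$, and the edges leaving this rectangle through its left, top and right sides are boundary edges, occupied on the left and vacant on the other two sides. For $i\le N$, let $\lambda^i$ list the columns of the occupied edges below row $i$ of the cap. These rows form a monotone triangle. If $\Omega$ is an $N\times N$ cap, we have {\it domain wall boundary conditions}, and the configurations are the alternating sign matrices.

The {\it GUE corners process} is the array $(\zeta^i_j)_{1\le j\le i}$ of the ordered eigenvalues of the upper left $i\times i$ corners of an infinite GUE matrix, normalized so that the diagonal entries have variance $1$. For domain wall boundary conditions, it was shown to be the limit of the top rows by Johansson and Nordenstam \cite{JN} for $\Delta=0$, by Gorin \cite{G}, building on \cite{GP}, for $a=b=c$, and by Gorin and Liechty \cite{GL} for all $\Delta<1$. Gorin and Nicoletti \cite[Conjecture~1.8]{GN} conjectured that, for all $\Delta<1$, this persists under much more general boundary conditions, for instance on polygons with axis-parallel sides. Our main theorem confirms this.

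\begin{theo}
\label{main}
Fix $a,b,c>0$ with $\Delta<1$, and fix $C_0\ge1$. For each $N$, take a domain with boundary conditions that admit a configuration and have an $(N,L)$-cap with $L\le C_0N$. Let $m_N$ and $\sigma_N^2$ be the mean and the variance of $\lambda^1_1$. Then there is a $C$, depending only on $a,b,c,C_0$, such that $N/C\le\sigma_N^2\le CN$ for all large $N$, and
$$
\left(\frac{\lambda^i_j-m_N}{\sigma_N}\right)_{1\le j\le i}\longrightarrow\ (\zeta^i_j)_{1\le j\le i}
$$
in the sense of finite-dimensional distributions.
\end{theo}

Nothing is assumed about the domain outside the cap, and no limit shape or non-degeneracy hypothesis is needed. For a dilated polygon with boundary values of domain wall type, the theorem applies to every side that joins two convex corners. If the domain is the cap itself, it describes the top of a random monotone triangle with an arbitrary bottom row in $[1,C_0N]$. The restriction on $\Delta$ is needed, since for $\Delta>1$ the fluctuations in the domain wall case are bounded \cite{GL}.

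\medskip

Let us compare this with earlier work. For lozenge tilings, which are determinantal, the corresponding universality theorem is due to Aggarwal and Gorin \cite{AG}. Dimitrov \cite{Di} and Dimitrov and Rychnovsky \cite{DR} found the GUE corners process for special solvable boundary data with $\Delta>1$. The recent results on the limit shape and the edge of alternating sign matrices \cite{BuO,Li} concern domain wall boundary conditions. To our knowledge, these were the only boundary conditions for which Theorem~\ref{main} was known when $\Delta\ne0$. Two standard tools are missing in our setting. There is no Izergin--Korepin determinant, and in the range $|a-b|<c<\max(a,b)$ the FKG lattice condition fails, so that the usual monotone couplings are unavailable.

We use the operator formula in three ways. First, it shows that row parameters can be permuted. Moving one of them through all rows, we obtain an inequality that replaces the second order differential equation of Schur functions and bounds the fluctuations from above (Section~\ref{fund}). Second, it provides eigenfunctions for the recursion, and these are positive because $\Delta<1$. They yield the lower bound on the variance (Section~\ref{lower}). Third, its operators are invisible on the scale $\sqrt N$, so that every limit comes from a unitarily invariant random matrix. A log-concavity inequality (Section~\ref{logc}) then singles out the GUE (Section~\ref{proof}). The idea of identifying such limits through the classification of invariant random matrices is due to Okounkov and Reshetikhin \cite{OR}; see also \cite{G}.

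\section{The recursion and the operator formula}
\label{recursion}

Throughout, $\Delta<1$ and $N\le L\le C_0N$. The letter $C$ stands for positive constants that depend only on $a,b,c,C_0$ and on the parameters displayed as subscripts, and that may change from line to line. We write $|k|=k_1+\dots+k_n$ and put
\begin{gather*}
u=b^2/c^2,\qquad v=a^2/c^2,\qquad w=1-u-v,\\
g(x)=ux+v/x+w,\qquad S(x,y)=v+wx+uxy.
\end{gather*}
Then $g(1)=1$. As $w=-2\Delta\sqrt{uv}$, the condition $\Delta<1$ says precisely that $g>0$ on $(0,\infty)$.

An entry $\lambda^i_j$ above the bottom row is {\it left-leaning} if it equals $\lambda^{i+1}_j$, {\it right-leaning} if it equals $\lambda^{i+1}_{j+1}$, and {\it special} otherwise. These three kinds correspond to the full, vertical and top-right vertices in row $i+1$ of the cap. Suppose the first $n$ rows contain $l$, $r$ and $s$ such vertices, so that $l+r+s=\binom n2$. These rows have $s+n$ left-bottom vertices, and $|\lambda^n|$ vertices with an occupied left edge. Up to additive constants, they therefore have $r+|\lambda^n|$ horizontal and $l-|\lambda^n|$ empty vertices, and their weight is proportional to $(b/a)^{|\lambda^n|}u^rv^l$.

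Let $\alpha(k)$ be the sum of $u^rv^l$ over all monotone triangles with bottom row $k$, and let $\PP_k$ be the corresponding probability measure. We have shown that the law of $\lambda^1,\ldots,\lambda^n$, given $\lambda^n=k$ and everything below, is $\PP_k$. Moreover,
\begin{equation}
\label{W}
\PP(\lambda^n=k)=\alpha(k)\,W(k),
\end{equation}
where $W(k)$ is, up to a factor independent of $k$, equal to $(b/a)^{|k|}$ times the partition function of the domain with the first $n$ rows of the cap removed.

Now we attach a parameter to each row. Put $Z_\emptyset=1$ and
\begin{equation}
\label{rec}
Z_k(x_1,\ldots,x_n)=\sum_\mu Z_\mu(x_1,\ldots,x_{n-1})\,x_n^{|k|-|\mu|}(ux_n)^{r}(v/x_n)^{l}g(x_n)^{s},
\end{equation}
where $\mu$ runs over the possible rows above $k$, and $l,r,s$ now count entries of $\mu$. Equivalently, the vertices in a row with parameter $x$ have the following weights.
$$
\begin{array}{cccccc}
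\text{empty}&\text{full}&\text{horizontal}&\text{vertical}&\text{left-bottom}&\text{top-right}\\
1&v&x&ux&x&g(x)
\end{array}
$$
Clearly $Z_k(1,\ldots,1)=\alpha(k)$. We need the following weighted version of the operator formula, which is due to Fischer and Schreier-Aigner \cite[Theorem~3.1]{FS}; see \cite[Sections~2 and~3]{FH} for the present normalization. For $k_1<\dots<k_n$,
\begin{equation}
\label{op}
Z_k(x_1,\ldots,x_n)=\left(\prod_{1\le p<q\le n}S(E_{k_p},E_{k_q})\right)\frac{\det_{1\le i,j\le n}\bigl(x_j^{k_i}\bigr)}{\prod_{1\le p<q\le n}(x_q-x_p)}.
\end{equation}
In particular, $Z_k$ is symmetric in $x_1,\ldots,x_n$. Letting all $x_i$ tend to $1$ gives $\alpha(k)=\prod_{p<q}S(E_{k_p},E_{k_q})D(k)$. As $S(1,1)=1$, this is a translation invariant polynomial whose homogeneous part of top degree is $D(k)$.

We also recall that $D(k)$ counts the monotone triangles without right-leaning entries, and that there are $\prod_{i<j}\frac{k_j-k_i+j-i}{j-i}$ arrays if rows are allowed to increase weakly. Hence
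\begin{equation}
\label{count}
D(k)\le\#\{\text{monotone triangles with bottom row }k\}\le2^{\binom n2}D(k).
\end{equation}

\section{The lemma on two rows}
\label{fund}

In \cite{F}, the operator formula is derived from an exchange relation that is preserved by the recursion. In this section we differentiate an exchange relation, namely the Yang--Baxter equation \cite{Bax}. This device goes back to Sutherland \cite{Su}.

The {\it charge} of a vertex in a row with parameter $x$ is $x\partial_x$ applied to the logarithm of its weight. The {\it moment} of the row is the sum over $n$ of $n$ times the charge in column $n$. Fix rows $\mu,\nu\subseteq[1,L]$ that can occur together as $\lambda^{j-1}$ and $\lambda^{j+1}$. Let $Z(x,y)$ be the total weight of the two rows of vertices between them, where the upper row has parameter $x$ and the lower row has parameter $y$. Let $\Phi^\uparrow$ be the mean moment of the upper row. Let $\Phi^\downarrow$ be the mean moment of the lower row after the two parameters have been interchanged.

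\begin{lem}
\label{two}
We have $Z(x,y)=Z(y,x)$. For $x,y$ in a fixed neighbourhood of $1$, there is a number $H=H(\mu,\nu;x,y)\ge0$ such that
\begin{gather}
H/C-CL\le\Phi^\downarrow-\Phi^\uparrow\le CH,\label{t1}\\
|(x\partial_x-y\partial_y)\log Z|\le C|x-y|\,(H+L),\label{t2}
\end{gather}
and such that, for $x=y=1$,
\begin{equation}
\label{t3}
\frac1{Z(1,1)}\,\frac{d^2}{dt^2}Z(e^t,e^{-t})\Big|_{t=0}\ge H/C-Cj.
\end{equation}
\end{lem}

{\it Proof.} Of the two horizontal edges between the columns $n$ and $n+1$, the number $o_n$ of occupied ones is determined by $\mu$ and $\nu$, and $o_0=2$, $o_L=0$. We call $n$ {\it mixed} if $o_n=1$. In this case there are two states, and we list first the one in which the upper edge is occupied. Then $Z=\M_1\cdots\M_L$, where $\M_n=\M_n(x,y)$ is given by this table.
$$
\begin{array}{l|ccc}
&o_{n-1}=0&o_{n-1}=1&o_{n-1}=2\\ \hline
n\notin\mu\cup\nu&1&\begin{pmatrix}x&xg(y)\\0&y\end{pmatrix}&xy\\[4mm]
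n\in\mu\cap\nu&u^2xy&\begin{pmatrix}uvy&0\\yg(x)&uvx\end{pmatrix}&v^2\\[4mm]
n\in\mu\setminus\nu&\bigl(g(x),\ uxg(y)\bigr)&\begin{pmatrix}vg(y)\\yg(x)\end{pmatrix}&\\[4mm]
n\in\nu\setminus\mu&&\begin{pmatrix}uxy\\y\end{pmatrix}&\bigl(xy,\ vx\bigr)
\end{array}
$$
Put $R_n=1$ if $n$ is not mixed, and otherwise
$$
R_n=\frac1{S(x,y)}\begin{pmatrix}xg(y)&uv(y-x)\\y-x&yg(x)\end{pmatrix}.
$$
This is the identity matrix if $x=y$. Let $\widetilde\M_n=\M_n(y,x)$. With the identities $S(x,y)=xg(x)+ux(y-x)$ and $yS(x,y)=xyg(y)+v(y-x)$, one checks entry by entry that
\begin{equation}
\label{ybe}
\M_nR_n=R_{n-1}\widetilde\M_n.
\end{equation}
This proves the symmetry of $Z$.

Let $F_n=\M_1\cdots\M_n$ and $B_n=\M_{n+1}\cdots\M_L$. By \eqref{ybe}, the same products for $\widetilde\M$ are $F_nR_n$ and $R_n^{-1}B_n$. With $\|\cdot\|$ denoting the sum of the entries, we define
$$
h_n=\|F_n\|\,\|B_n\|/Z,\qquad H=\sum_{n\text{ mixed}}h_n.
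$$
Note that $h_n=1$ if $n$ is not mixed, and that $\|F_{n-1}\|/\|F_n\|$ lies between $1/C$ and $C$.

Put $K_n=(x\partial_xR_n)R_n^{-1}$ and $\Gamma_n=F_nK_nB_n/Z$. Differentiating \eqref{ybe} gives
$$
R_{n-1}(x\partial_x\widetilde\M_n)R_n^{-1}-x\partial_x\M_n=\M_nK_n-K_{n-1}\M_n.
$$
We multiply by $nF_{n-1}/Z$ from the left and by $B_n$ from the right, and sum over $n$. Since $\Gamma_n=0$ unless $n$ is mixed, we obtain
$$
\Phi^\downarrow-\Phi^\uparrow=\sum_{n=1}^Ln(\Gamma_n-\Gamma_{n-1})=-\sum_{n\text{ mixed}}\Gamma_n.
$$
At $x=y=1$, the off-diagonal entries of $K_n$ are $-uv$ and $-1$. So they are at most $-1/C$ nearby. As $F_nB_n=Z$, it follows that $h_n/C-C\le-\Gamma_n\le Ch_n$ for mixed $n$, and this proves \eqref{t1}.

Next we apply $\partial=x\partial_x-y\partial_y$ to both $Z=\prod\M_n$ and $Z=\prod\widetilde\M_n$, and add the results:
\begin{equation}
\label{dZ}
2\,\partial Z=\sum_{n=1}^LF_{n-1}\mathsf N_nB_n,\qquad\mathsf N_n=\partial\M_n+R_{n-1}(\partial\widetilde\M_n)R_n^{-1}.
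\end{equation}
The matrix $\mathsf N_n$ vanishes for $x=y$. Its entries are therefore $O(|x-y|)$, and \eqref{t2} follows.

Finally, let $x=e^t$ and $y=e^{-t}$, so that $\partial=d/dt$, and let primes denote derivatives at $t=0$. By \eqref{dZ},
$$
2Z''=\sum_{n=1}^LF_{n-1}\mathsf N_n'B_n,\qquad\mathsf N_n'=2\M_n''-R_{n-1}'\M_n'+\M_n'R_n'.
$$
If $\M_n$ is a scalar, then $\mathsf N_n'=0$. If $\M_n$ is a vector, then its entries are positive, so the summand is $O(Z)$ and $h_n\le C$. If $\M_n$ is a $2\times2$ matrix, then exactly one of its entries vanishes. The entry of $\mathsf N_n'$ in that position is $4$ if $n\notin\mu\cup\nu$, and $4u^2v^2$ if $n\in\mu\cap\nu$. For the other three positions $(p,q)$ we have $F_{n-1}(p)B_n(q)\le CZ$. So the summand is at least $(h_n/C-C)Z$. Altogether,
$$
Z''/Z\ge H/C-C\,\#\{n\text{ mixed}\}.
$$
Suppose that $n$ is mixed and that none of the columns $n-d+1,\ldots,n+d$ lies in $\mu\cup\nu$. These columns all carry the matrix $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Hence $F_n(2)\ge dF_n(1)$ and $B_n(1)\ge dB_n(2)$, which gives $h_n\ge d/2$. Consequently, at most $4dj+2H/d$ positions are mixed. Taking for $d$ a large constant, we obtain \eqref{t3}. \qed

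\medskip

Summing Lemma~\ref{two} over all rows gives two estimates for an arbitrary bottom row.

\begin{lem}
\label{est}
Let $k\subseteq[1,L]$ have $N\ge3$ entries. Let $m$ and $\sigma^2$ be the mean and the variance of $\lambda^1_1$ under $\PP_k$, and put $\ell=\lambda^2_2-\lambda^2_1$. Then, for $d\ge0$ and $i\le N$,
\begin{gather}
\PP_k(\ell\ge d\sqrt N)\le Ce^{-d^2/C},\label{gap}\\
\EE_k\sum_{j=1}^i(\lambda^i_j-m)^2\le Ci^2(\sigma^2+i).\label{second}
\end{gather}
\end{lem}

{\it Proof.} Let $G=\log Z_k(e^{t_1},\ldots,e^{t_N})$, where all $|t_i|$ are at most a small constant $t_0$. Consider the measure in which $e^{t_1}$ is attached to row $j$ and the other parameters are attached to the remaining rows in their original order. Let $\Phi_j$ be the mean moment of row $j$ under this measure, so that $|\Phi_j|\le CL^2$. Passing from $j$ to $j+1$ interchanges two adjacent parameters, and by Lemma~\ref{two} this preserves the law of $(\lambda^{j-1},\lambda^{j+1})$. Thus $\Phi_{j+1}-\Phi_j$ is the mean of $\Phi^\downarrow-\Phi^\uparrow$, and $(\partial_{t_1}-\partial_{t_{j+1}})G$ is the mean of $(x\partial_x-y\partial_y)\log Z$. By \eqref{t1} and \eqref{t2}, and because the differences $\Phi_{j+1}-\Phi_j$ telescope,
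$$
\sum_{j:\,t_j\ne t_1}\frac{|(\partial_{t_1}-\partial_{t_j})G|}{|t_1-t_j|}\le CL^2.
$$
By symmetry, the same holds with $t_2$ in place of $t_1$. At the point $(t,-t,0,\ldots,0)$, each of these two sums has $N-2$ equal terms. This gives $|(\partial_{t_1}-\partial_{t_2})G|\le CN|t|$, and after integration
\begin{equation}
\label{mgf}
\EE_k\,\frac{Z_{\lambda^2}(e^t,e^{-t})}{\alpha(\lambda^2)}=\frac{Z_k(e^t,e^{-t},1,\ldots,1)}{\alpha(k)}\le e^{CNt^2}.
\end{equation}
By \eqref{rec}, we have $\alpha(\lambda^2)=\ell-1+u+v$ and
\begin{equation}
\label{Z2}
Z_{\lambda^2}(e^t,e^{-t})=ue^{(\ell-1)t}+ve^{-(\ell-1)t}+g(e^{-t})\sum_{p=1}^{\ell-1}e^{(2p-\ell)t}.
\end{equation}
Hence $\EE_ke^{t\ell/2}\le Ce^{CNt^2}$ for $0\le t\le t_0$. In \eqref{gap} we may assume $d\le C_0\sqrt N$, and then it follows by taking for $t$ a small multiple of $d/\sqrt N$.

Now let all $t_i$ be $0$. Given $\lambda^2$, the variance of $\lambda^1_1$ is at least $\ell^2/C$. By \eqref{Z2}, the second derivative at $t=0$ of the ratio in \eqref{mgf} is therefore at most $C\,\EE_k\ell^2\le C\sigma^2$. As $Z_k$ is symmetric, this derivative is the mean of the left-hand side of \eqref{t3}, for every $j$. So \eqref{t1} and \eqref{t3} imply
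$$
\Phi_{j+1}-\Phi_j\le C(\sigma^2+j).
$$
Let $P_i$ denote the left-hand side of \eqref{second}. The mean total charge of row $i$ is $\partial_{t_i}G=\partial_{t_1}G=m$. The charge in column $n$ of this row is
$$
\#\{j:\lambda^i_j\ge n\}-\#\{j:\lambda^{i-1}_j\ge n\},
$$
up to a bounded correction that vanishes unless $n\in\lambda^{i-1}$. We multiply by $n-\frac12-m$, sum over $n$ and use the Cauchy--Schwarz inequality for the corrections:
$$
\Phi_i-(m+\tfrac12)m=\tfrac12(P_i-P_{i-1}-m^2)+O\bigl(\sqrt{iP_{i-1}}+i\bigr).
$$
Subtracting the case $i=1$, where $P_0=0$ and $P_1=\sigma^2$, we find
$$
P_i-P_{i-1}\le Ci(\sigma^2+i)+C\sqrt{iP_{i-1}}.
$$
Now \eqref{second} follows by induction on $i$. \qed

\section{Eigenfunctions of the recursion and the variance}
\label{lower}

In this section we prove that $\sigma^2\ge N/C$ for every bottom row. If this failed, then by \eqref{second} the entries would essentially be confined to a cone with apex $m$. We exclude this by comparing the rightmost diagonals with a Markov chain whose particles repel each other. The chain is an interacting version of the non-colliding random walks of \cite{KOR}, with \eqref{op} in the role of the Vandermonde determinant.

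For strictly increasing $\mu,\nu\in\mathbb{Z}^J$ with $\mu_1\le\nu_1\le\mu_2\le\dots\le\mu_J\le\nu_J$, let
$$
\tau(\mu,\nu)=u^{\#\{l\,:\,\nu_l=\mu_l\}}\,v^{\#\{l\,:\,\nu_l=\mu_{l+1}\}},
$$
and let $\tau(\mu,\nu)=0$ for all other pairs. This is the weight that links the last $J$ entries of two consecutive rows of a monotone triangle. We write $\overline Z$ for $Z$ with $u$ and $v$ interchanged, and put $\Lambda(z)=u+z/(1-z)$.

\begin{lem}
\label{eigen}
For $z_1,\ldots,z_J\in(0,1)$,
$$
\sum_\nu\tau(\mu,\nu)\,\overline Z_\nu(z_1,\ldots,z_J)=\Lambda(z_1)\cdots\Lambda(z_J)\,\overline Z_\mu(z_1,\ldots,z_J).
$$
\end{lem}

{\it Proof.} By continuity, we may assume that the $z_p$ are distinct. We let $n\to\infty$ in $\overline Z_{(\mu,n)}(z_1,\ldots,z_J,1)$. By \eqref{rec}, the limit is the left-hand side. In \eqref{op}, only those terms of the determinant survive in which the exponent $n$ belongs to the variable $1$. Their sum is $\overline Z_\mu(z_1,\ldots,z_J)\prod_p(u+wz_p+vz_p)/(1-z_p)$, which is the right-hand side. \qed

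\medskip

Write $\overline Z_\mu(z,\ldots,z)=z^{|\mu|}A_z(\mu)$. Then $A_z(\mu)$ is a sum, over the monotone triangles with bottom row $\mu$, of products of $\binom J2$ factors, each of which is $vz$, $u/z$ or $g(1/z)$. These factors are positive because $\Delta<1$.

Given $\beta\ge\frac1{16}$, choose $z\in(0,1)$ with
$$
\beta=\frac{z\Lambda'(z)}{\Lambda(z)}=\frac z{(1-z)(u+(1-u)z)}.
$$
Then $z\ge1/C$ and $z^\beta\ge1/C$, uniformly in $\beta$. Put $Q(\mu,\nu)=\tau(\mu,\nu)z^{|\nu|-|\mu|}\Lambda(z)^{-J}$. By Lemma~\ref{eigen}, the numbers $Q(\mu,\nu)A_z(\nu)/A_z(\mu)$ are transition probabilities. The {\it chain with speed $\beta$} is the resulting Markov chain $(\mu^t)_{t\ge0}$, started at $\mu^0=\lceil\beta\rceil\cdot(-J,\ldots,-2,-1)$. Again by Lemma~\ref{eigen},
\begin{equation}
\label{mart}
\EE\,\frac{\overline Z_{\mu^t}(z_1,\ldots,z_J)}{\overline Z_{\mu^t}(z,\ldots,z)}=\frac{\overline Z_{\mu^0}(z_1,\ldots,z_J)}{\overline Z_{\mu^0}(z,\ldots,z)}\prod_{p=1}^J\left(\frac{\Lambda(z_p)}{\Lambda(z)}\right)^t.
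\end{equation}
The next lemma says that the chain runs ahead of its speed at first, but not in the long run. It will be important that $M$ does not depend on $\beta$.

\begin{lem}
\label{spread}
For every $K\ge1$ there is a positive integer $M$ such that the following holds for the chain with any speed $\beta\ge\frac1{16}$, provided that $J\ge C_{\beta,K}$.
\begin{enumerate}
\item The probability that $\sum_l(\mu^t_l-\beta t)_+\le K\beta J^2$ for all $0\le t\le MJ$ is at most $\exp(-J^2/C_{\beta,K})$.
\item If $\varepsilon>0$ and $t\ge C_{\beta,\varepsilon}J$, then $\PP(\mu^t_J\le(\beta+\varepsilon)t)\ge\frac12$.
\end{enumerate}
\end{lem}

{\it Proof.} (1) Take all $z_p=ze^{-\eta}$ in \eqref{mart}, with $0<\eta\le1$. As $|\log(A_{ze^{-\eta}}/A_z)|\le C\eta J^2$, we get
$$
\EE\,e^{-\eta(|\mu^t|-|\mu^0|)}\le\exp\bigl(C\eta J^2-\eta\beta Jt+C_\beta\eta^2Jt\bigr).
$$
Choose $\eta$ small in terms of $\beta$ and $M$. By Markov's inequality, outside an event of probability $\exp(-J^2/C_{\beta,M})$ we have $\sum_l(\mu^t_l-\beta t)\ge-C\beta J^2$ for all $t\le MJ$. So it suffices to bound the probability that
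\begin{equation}
\label{dense}
\sum_l|\mu^t_l-\beta t|\le K'\beta J^2\qquad\text{for all }0\le t\le MJ,
\end{equation}
where $K'=2K+C$ depends neither on $\beta$ nor on $M$.

We claim that, with $d_l=\mu_{l+1}-\mu_l$,
\begin{equation}
\label{loss}
\sum_\nu Q(\mu,\nu)\le\prod_{l=1}^{J-1}\bigl(1-z^{d_l}/C\bigr).
\end{equation}
Let $G_l$ be the sum of $\tau(\mu,\nu)z^{|\nu|-|\mu|}$ over $\nu$ for the system consisting of the particles $l,\ldots,J$ only. Then $G_{J+1}=1$, $G_J=\Lambda(z)$ and
$$
G_l=(u+z+\dots+z^{d_l-1})\,G_{l+1}+vz^{d_l}(G_{l+1}-uG_{l+2}).
$$
If $G_{l+1}\le\Lambda(z)G_{l+2}$, this gives
$$
\frac{G_l}{G_{l+1}}\le\Lambda(z)-\frac{z^{d_l}}{1-z}+vz^{d_l}\Bigl(1-\frac u{\Lambda(z)}\Bigr)=\Lambda(z)\left(1-\frac{z^{d_l+1}\,g(1/z)}{(u+(1-u)z)^2}\right).
$$
Since $g>0$, the claim follows by downward induction on $l$.

Under \eqref{dense}, at least half of the particles lie within $2K'\beta J$ of $\beta t$, and so at least $J/5$ of the gaps are at most $16K'\beta$. Then the right-hand side of \eqref{loss} is at most $e^{-J/C_K}$. Furthermore, \eqref{dense}, the inequality of the arithmetic and geometric means, and the bound $\prod_{i<j}(j-i)\ge(J/C)^{\binom J2}$ give $D(\mu^t)\le(C_K\beta)^{\binom J2}$, whereas $D(\mu^0)\ge\beta^{\binom J2}$. By \eqref{count}, we thus have $A_z(\mu^{MJ})/A_z(\mu^0)\le\exp(C_KJ^2)$. The probability of \eqref{dense} is therefore at most $\exp(C_KJ^2-MJ^2/C_K)$, and this is at most $e^{-J^2}$ if $M$ is large in terms of $K$.

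(2) Take $z_1=ze^\eta$ with $\eta>0$ small, and $z_p=z$ for $p>1$. The ratio $\overline Z_\nu(z_1,\ldots,z_J)/\overline Z_\nu(z,\ldots,z)$ is then the mean of $e^{\eta\lambda^1_1}$ over the triangles with bottom row $\nu$, weighted as in $A_z(\nu)$. For $\nu=\mu^0$ it is at most $1$. In general, fix all entries of the triangle except for the last entry of each row. With $d=\nu_J-\nu_1$, there are at most $\binom{d+J}J\le C_\eta^Je^{\eta^2d}$ completions. Their weights agree up to a factor $C^J$, and in one of them all the last entries equal $\nu_J$. So the ratio is at least $C_\eta^{-J}e^{\eta\nu_J-\eta^2d}$. As $\mu^t_1\ge-\lceil\beta\rceil J$, equation \eqref{mart} yields
$$
\EE\,e^{(\eta-\eta^2)\mu^t_J}\le C_{\beta,\eta}^J\exp\bigl((\eta\beta+C_\beta\eta^2)t\bigr).
$$
The assertion follows from Markov's inequality if $\eta$ is small in terms of $\beta$ and $\varepsilon$. \qed

\medskip

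We return to the setting of Lemma~\ref{est}. For a given $J$, let $\xi^i_l=\lambda^i_{i-J+l}$, $1\le l\le J$, be the last $J$ entries of row $i$. We compare them with the chain by exchanging maxima and minima, in the spirit of cluster swapping \cite{Sh}. Since $u$ and $v$ may exceed $1$, the exchange can lose weight. We make the loss negligible by choosing a suitable translate of the chain.

\begin{lem}
\label{push}
For every $C_1>0$ there is a positive integer $M$ with the following property. For every $\beta\ge\frac18$ there is an $M_\beta\ge M+2$ such that, for every $\delta>0$, the $\PP_k$-probability that there exist $J\ge\delta N$ and $T\in[M_\beta J,N]$ with
\begin{gather}
\xi^{2J}_1\ge m-C_1J,\qquad\xi^T_1\ge m+\beta T,\label{ends}\\
\sum_l(\xi^i_l-m-\beta i)_+\le\beta J^2\quad\text{for all }2J\le i\le(M+2)J\label{flat}
\end{gather}
tends to $0$ as $N\to\infty$, uniformly in $k$.
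\end{lem}

{\it Proof.} Let $M$ be given by Lemma~\ref{spread} for $K=6+16(C_1+2)$, and put $\varepsilon=1/(16M)$. Fix $J$ and $T$, and let $\mathcal A$ be the event defined by \eqref{ends} and \eqref{flat}. Run an independent chain with speed $\beta'=\beta-\varepsilon$ up to time $T-2J$, and let $\mathcal B$ be the event that $\mu^{T-2J}_J\le\beta(T-2J)$. By Lemma~\ref{spread}(2), we have $\PP(\mathcal B)\ge\frac12$ if $M_\beta$ is large enough.

Let $(\lambda,\mu)\in\mathcal A\times\mathcal B$, and let $s$ be one of the $J$ integers in $(m-(C_1+1)J,\,m-C_1J]$. Let $\Sigma$ be the set of positions $(i,l)$, $2J\le i\le T$, at which $\mu^{i-2J}_l+s>\xi^i_l$. By \eqref{ends}, it meets neither row $2J$ nor row $T$. We replace
$$
\xi^i_l\ \text{ by }\ \max(\xi^i_l,\ \mu^{i-2J}_l+s)\qquad\text{and}\qquad\mu^{i-2J}_l\ \text{ by }\ \min(\xi^i_l-s,\ \mu^{i-2J}_l).
$$
All interlacing and strictness conditions are preserved by maxima and minima, and the entries of $\lambda$ to the left of $\xi$ only impose lower bounds on $\xi$. So we obtain a monotone triangle $\widehat\lambda$ with bottom row $k$, and a trajectory $\widehat\mu$ with the same endpoints as $\mu$. For $t\le MJ$, it follows from \eqref{flat} that
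$$
\sum_l(\widehat\mu^{\,t}_l-\beta't)_+\le\beta J^2+J\bigl((C_1+1)J+2\beta J+\varepsilon t\bigr)\le K\beta'J^2.
$$
Thus $\widehat\mu$ lies in the event of Lemma~\ref{spread}(1).

The factors $u$ and $v$ sit on the {\it bonds} $\{(i,l),(i+1,l)\}$ and $\{(i,l+1),(i+1,l)\}$. Call a bond {\it cut} if exactly one of its ends is in $\Sigma$. The number of $s$ for which a given bond is cut is at most the sum of the absolute increments of $\xi$ and of $\mu$ along it. The bonds lie on at most $2N$ diagonals, on each of which $\xi$ and $\mu$ are monotone with range at most $C_\beta N$. Hence there is an $s$ with at most $C_\beta N^2/J\le C_{\beta,\delta}N$ cut bonds, and we use the smallest such $s$.

The probability of a trajectory is the product of its weights $\tau$ times a function of its endpoints. So the probabilities of $(\lambda,\mu)$ and $(\widehat\lambda,\widehat\mu)$ differ only through the cut bonds, and through the at most $N$ factors $v$ that link $\xi_1$ to the rest of the triangle. Their ratio is at most $\exp(C_{\beta,\delta}N)$. Moreover, $(\lambda,\mu)$ can be recovered from $(\widehat\lambda,\widehat\mu)$, the number $s$ and the set of cut bonds, because the latter determines $\Sigma$. Consequently,
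$$
\PP_k(\mathcal A)\,\PP(\mathcal B)\le\exp\bigl(C_{\beta,\delta}N\log N-J^2/C_{\beta,K}\bigr).
$$
Summing over $J\ge\delta N$ and $T$ completes the proof. \qed

\begin{lem}
\label{var}
In the setting of Lemma~\ref{est}, we have $\sigma^2\ge N/C$ for all large $N$, uniformly in $k$.
\end{lem}

{\it Proof.} Suppose that $\sigma^2=o(N)$ along a sequence of bottom rows. The entries of $k$ are distinct, so at least $N/4$ of them are $\ge m+N/8$, or at least $N/4$ of them are $\le m-N/8$. Reflecting the triangle only interchanges $u$ and $v$. Hence we may assume that the first case occurs along the whole sequence.

Let $p_i=\sum_j(\lambda^i_j-m)^2$. By \eqref{second}, there is a constant $C_2$ such that $\EE_kp_i\le C_2i^3$ whenever $i\ge\sigma^2$. Put $C_1=8\sqrt{C_2}$, and take $M$ from Lemma~\ref{push}. Call $J$ {\it good} if $p_i\le8C_2i^3$ for $i=2J$ and for $i=(M+2)J$. For $\sigma^2\le J\le N/(M+2)$, this has probability at least $\frac34$. If $J$ is good, then the first inequality in \eqref{ends} holds.

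Suppose that $J$ is good, that $\beta\ge\frac18$, and that \eqref{flat} fails in row $i$. We draw two conclusions. First, as $\xi^i_l$ increases weakly with $i$, we have $\beta J^2<\sqrt{J\,p_{(M+2)J}}$, and so
\begin{equation}
\label{bmax}
\beta^2<8C_2(M+2)^3.
\end{equation}
Second, put $\gamma=1/(16(M+2))$. Then $\sum_l(\xi^i_l-m-(\beta+\gamma)i)_+\ge J^2/16$. Hence at least $J^2/(16L)$ entries of row $i$ are $\ge m+(\beta+\gamma)i$, and $i\ge2J$.

Let $\beta_r=\frac18+r\gamma$, and fix $n$ such that $\beta_n$ violates \eqref{bmax}. Let $M^*$ be the largest of $4,M_{\beta_0},\ldots,M_{\beta_n}$. Choose constants $\delta_1>\dots>\delta_{2n+2}>0$ with $M^*\delta_1\le1$, $M^*\delta_{q+1}\le\delta_q$ and $\delta_{q+1}\le\delta_q^2/(32C_0)$, and put $J_q=\lfloor\delta_qN\rfloor$. For large $N$, Markov's inequality shows that at least $n+1$ of the $J_q$ are good with probability at least $\frac12$. So there is a triangle for which this happens, and for which none of the events of Lemma~\ref{push} with $\beta\in\{\beta_0,\ldots,\beta_n\}$ and $\delta=\delta_{2n+2}/2$ occurs.

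We go through its good values of $J$ in decreasing order. For the first one, \eqref{ends} holds with $\beta=\beta_0$ and $T=N$, and so \eqref{flat} fails in some row $i$. By the second conclusion and the choice of the $\delta_q$, condition \eqref{ends} holds for the next good value with $\beta=\beta_1$ and $T=i$. So \eqref{flat} fails again. After $n+1$ steps we obtain \eqref{bmax} for $\beta_n$, a contradiction. \qed

\section{Log-concavity}
\label{logc}

Now we consider the whole domain. For intervals $I_1,\ldots,I_n$, let $W(I_1,\ldots,I_n)$ be the sum of the numbers $W(k)$ in \eqref{W} over all $k$ with $k_j\in I_j$ for all $j$. The following lemma is the only property of the rest of the domain that we use. The use of stable polynomials in its proof is borrowed from work on Eulerian orientations and the Bethe approximation \cite{BC,SV}. The lattice condition for $c\ge\max(a,b)$ is well known, see e.g.\ \cite{DKMO}.

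\begin{lem}
\label{switch}
Let $2\le n<N$, let $I_1<\dots<I_{n-2}<A<B$ be disjoint intervals, and write $I=(I_1,\ldots,I_{n-2})$. Then
$$
W(I,A,A)\,W(I,B,B)\le W(I,A,B)^2.
$$
\end{lem}

{\it Proof.} Let $\Omega'$ be the domain without the first $n$ rows of the cap.

First assume that $-1\le\Delta<1$, so that $a,b,c$ satisfy the triangle inequalities. A polynomial is {\it stable} if it is identically zero or has no zero with all variables in the open upper half-plane. Stability is preserved by taking products, scaling variables by positive numbers, identifying variables, differentiating, and specializing a variable to a real number \cite[Lemma~2.4]{Wa}. In particular, it is preserved by extracting the coefficient of a power of a variable.

Direct the occupied edges to the right or down, and the vacant edges to the left or up. Give each edge a variable. The possible pairs of incoming edges at a vertex, together with their weights, are recorded by the quadratic form
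$$
f=a(y_{\rm t}y_{\rm l}+y_{\rm b}y_{\rm r})+b(y_{\rm l}y_{\rm b}+y_{\rm t}y_{\rm r})+c(y_{\rm l}y_{\rm r}+y_{\rm t}y_{\rm b})
$$
in the variables of its top, left, bottom and right edges. Up to a factor $\frac12$, its eigenvalues are $a+b+c$, $a-b-c$, $b-a-c$ and $c-a-b$, and only the first is positive. Suppose that $f(p+\mathrm iq)=0$ for real vectors $p,q$, where $q$ has positive entries. Then $f(p)=f(q)>0$, and $p$ is orthogonal to $q$ with respect to $f$. This is impossible, so $f$ is stable.

Multiply these forms over all vertices of $\Omega'$. For each interior edge, extract the coefficient of the first power of its variable. For each boundary edge other than those below row $n$ of the cap, extract the coefficient of the prescribed power. The remaining variables correspond to the columns of the cap, and we scale that of column $p$ by $(b/a)^p$. Up to a constant factor, the result is $\sum_kW(k)y_{k_1}\cdots y_{k_n}$, and so this polynomial is stable. Identify the variables within each of our intervals, set all others to $0$, and extract the coefficient of the first power for each $I_j$. We find that $W(I,A,A)X^2+W(I,A,B)XY+W(I,B,B)Y^2$ is stable. Its discriminant is therefore non-negative, which implies the assertion.

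Now assume that $\Delta<-1$, so that $c>\max(a,b)$. Configurations on $\Omega'$ correspond to height functions $\eta$ on the corners of its unit squares: a step to the right or upwards raises $\eta$ by $1$ if it crosses an occupied edge, and lowers $\eta$ by $1$ otherwise. In terms of the four surrounding heights, the weight of a vertex is
$$
c\,(a/c)^{|\eta_{\rm NE}-\eta_{\rm SW}|/2}\,(b/c)^{|\eta_{\rm NW}-\eta_{\rm SE}|/2}.
$$
This is log-supermodular on height functions of a fixed parity. By the four functions theorem \cite{AD}, the partition function is a log-supermodular function of the boundary heights.

Let $\eta_k$ denote the boundary heights for the row $k$, normalized so that they do not depend on $k$ away from the top side of what remains of the cap. Take $k=(z,p,q)$ in $I\times A\times A$ and $k'=(z',p',q')$ in $I\times B\times B$. Then $\eta_k-\eta_{k'}$ equals $4$ between the columns $q$ and $p'$, and is at most $2$ elsewhere. Hence the maximum and the minimum of $\eta_k-2$ and $\eta_{k'}$ are $\eta_{(z',q,q')}$ and $\eta_{(z,p,p')}-2$. This gives $W(k)W(k')\le W(z,p,p')W(z',q,q')$, and the assertion follows by summation. \qed

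\begin{lem}
\label{tight}
We have $\PP(|\lambda^1_1-m_N|\ge d\sqrt N)\le Ce^{-d^2/C}$. For each fixed $n$, the vectors $(\lambda^n-m_N)/\sqrt N$ are tight.
\end{lem}

{\it Proof.} Write $\lambda^2=(p,q)$. The bound \eqref{gap} for $\ell=q-p$ holds conditionally on $\lambda^N$, and hence unconditionally. Also, $\alpha(\lambda^2)$ lies between $\ell/C$ and $C\ell$. Let $d\ge1$, $A=(-\infty,y]$ and $B=[y+d\sqrt N,\infty)$. By \eqref{W} and \eqref{gap}, we have $W(A,B)\le Ce^{-d^2/C}/\sqrt N$. By the Cauchy--Schwarz inequality,
$$
W(A,A)\ge\frac{\PP(q\le y)^2}{\EE\,\alpha(\lambda^2)}\ge\frac{\PP(q\le y)^2}{C\sqrt N},
$$
and similarly for $B$. So Lemma~\ref{switch} gives
$$
\PP(q\le y)\,\PP(p\ge y+d\sqrt N)\le Ce^{-d^2/C}\qquad\text{for all }y.
$$
If $y_0$ is a median of $\lambda^1_1$, then \eqref{gap} shows that $q\le y_0+C\sqrt N$ and $p\ge y_0-C\sqrt N$ each have probability at least $\frac14$. Since $q-\ell\le\lambda^1_1\le p+\ell$, the tail bound follows with $y_0$ in place of $m_N$. This implies $|m_N-y_0|\le C\sqrt N$, and thus the first assertion.

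For $i\ge2$, condition on all entries except $\lambda^i_i$. This entry then ranges over a subinterval of $[\lambda^1_1,\lambda^{i+1}_{i+1}]$ with the same right end, and its values have comparable probabilities. Hence $\PP(\lambda^{i+1}_{i+1}-\lambda^1_1\ge2d)\le C\,\PP(\lambda^i_i-\lambda^1_1\ge d)$. The first entries of the rows are treated in the same way, and tightness follows from \eqref{gap} by induction. \qed

\section{Proof of the theorem}
\label{proof}

Conditioning on $\lambda^N$ and applying Lemma~\ref{var} gives $\sigma_N^2\ge N/C$, and Lemma~\ref{tight} gives $\sigma_N^2\le CN$. By Lemma~\ref{tight}, every subsequence has a further subsequence along which $\sigma_N^2/N$ converges and the rows $(\lambda^n-m_N)/\sqrt N$ converge jointly in distribution to vectors $y^n\in\mathbb{R}^n$. The limit $y^1$ has mean $0$, variance $\lim\sigma_N^2/N>0$, and finite exponential moments of all orders.

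We first show that the $y^n$ come from a random matrix. Fix $n$ and distinct real numbers $t_1,\ldots,t_n$, and put $x_j=e^{\mathrm it_j/\sqrt N}$. With $dU$ denoting the Haar probability measure on $U(n)$, let
$$
\mathcal I(y)=\int e^{\mathrm i\tr(\diag(t)\,U\diag(y)\,U^*)}\,dU.
$$
By the Harish-Chandra--Itzykson--Zuber formula, the quotient in \eqref{op} is equal to $(1+o(1))D(k)\,\mathcal I(k/\sqrt N)$ for all $k\in\mathbb{Z}^n$, where the factor $1+o(1)$ does not depend on $k$. The operator in \eqref{op} is a fixed linear combination of shifts, and it maps $D$ to $\alpha$. Each of these shifts changes $\mathcal I(k/\sqrt N)$ by $O(N^{-1/2})$. For strictly increasing $k$, it takes $D(k)$ to a number that is $O(D(k))$, and hence $O(\alpha(k))$ by \eqref{count}. Therefore
$$
Z_k(x_1,\ldots,x_n)/\alpha(k)=\mathcal I(k/\sqrt N)+o(1),
$$
uniformly in $k$. By \eqref{rec}, the left-hand side is also $\EE_k\prod_jx_j^{|\lambda^j|-|\lambda^{j-1}|}+o(1)$. We multiply by $\prod_jx_j^{-m_N}$, average over $k=\lambda^n$, and pass to the limit. With $d_j=|y^j|-|y^{j-1}|$, this gives
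$$
\EE\,e^{\mathrm i(t_1d_1+\dots+t_nd_n)}=\EE\,\mathcal I(y^n).
$$
In other words, the unitarily invariant matrix $X_n=U\diag(y^n)U^*$ has diagonal distributed as $(d_1,\ldots,d_n)$. The law of an invariant matrix is determined by that of its diagonal. So the $X_n$ are distributed as the corners of an infinite invariant Hermitian matrix $X$.

By the theorem of Pickrell \cite{Pi} and Olshanski and Vershik \cite{OV}, see also \cite{BO}, the law of $X$ is a mixture of invariant laws under which the diagonal entries are independent with characteristic function
$$
e^{\mathrm i\gamma_1t-\gamma_2t^2/2}\prod_{r\ge1}\frac{e^{-\mathrm i\omega_rt}}{1-\mathrm i\omega_rt},\qquad\gamma_1,\omega_r\in\mathbb{R},\quad\gamma_2\ge0,\quad\sum_r\omega_r^2<\infty.
$$
If some $\omega_r$ is non-zero, this distribution has an infinite exponential moment. Since $d_1=y^1$ has none, all $\omega_r$ vanish almost surely. Thus $X$ is $\gamma_1$ times the identity plus $\sqrt{\gamma_2}$ times an independent GUE matrix, where the pair $(\gamma_1,\gamma_2)$ may be random. We have to show that it is not.

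For a set $\mathcal S\subseteq\mathbb{R}^n$, put $\mathcal W(\mathcal S)=\EE[\mathbf 1(y^n\in\mathcal S)/D(y^n)]$, with $1/0=\infty$. Let $I_1<\dots<I_{n-2}<A<B$ be disjoint compact intervals, and apply Lemma~\ref{switch} to their images under $y\mapsto m_N+\sqrt Ny$. We use \eqref{W} and the fact that $\alpha(\lambda^n)N^{-n(n-1)/4}$ converges to $D(y^n)$. We apply Fatou's lemma on the left, and on the right we use that $D$ is bounded away from $0$ on $I\times A\times B$. This gives
\begin{equation}
\label{lim}
\mathcal W\bigl((I\times A\times A)^\circ\bigr)\ \mathcal W\bigl((I\times B\times B)^\circ\bigr)\le\mathcal W(I\times A\times B)^2<\infty,
\end{equation}
whenever both factors on the left are positive. Here $^\circ$ denotes the interior.

Suppose that $\PP(\gamma_2=0)>0$, and take $n=2$. Then there is a point every neighbourhood $A$ of which satisfies $\mathcal W((A\times A)^\circ)=\infty$. If $A$ is small, there is a disjoint interval $B$ with $\mathcal W((B\times B)^\circ)>0$. This is clear if $\PP(\gamma_2>0)>0$, and otherwise it holds because $\gamma_1=y^1$ has positive variance. This contradicts \eqref{lim}. So $\gamma_2>0$ almost surely. By the formula for the GUE eigenvalue density, $\mathcal W$ has on $\{y_1<\dots<y_n\}$ a density proportional to $D(y)\rho_n(y)$, where
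$$
\rho_n(y)=\EE\left[\gamma_2^{-n^2/2}\exp\Bigl(-\frac1{2\gamma_2}\sum_j(y_j-\gamma_1)^2\Bigr)\right].
$$

Suppose next that the support of $\gamma_2$ contains two points $0<\theta<\theta'$. Let $n$ be large, and choose the $I_j$ inside $[-1,0]$. Let $A$ and $B$ be the intervals of length $1$ with left ends $n\sqrt{\theta/2}$ and $n\sqrt{\theta'/2}$. For the three boxes in \eqref{lim}, put $\vartheta=\theta$, $\theta'$ and $(\theta+\theta')/2$, respectively. On each box, $\sum_j(y_j-\gamma_1)^2$ is $\vartheta n^2+O(n)$ for bounded $\gamma_1$, and is at least $\vartheta n^2-O(n)$ for all $\gamma_1$. The function $\gamma\mapsto\gamma^{-1}e^{-\vartheta/\gamma}$ has the maximum $(e\vartheta)^{-1}$, attained at $\gamma=\vartheta$. Hence
$$
\rho_n\ge(e\vartheta)^{-n^2/2}e^{-o(n^2)}\ \text{ on the first two boxes},\qquad\rho_n\le(e\vartheta)^{-n^2/2}e^{O(n)}\ \text{ on the third}.
$$
The integrals of $D$ over the ordered parts of the three boxes agree up to factors $e^{O(n\log n)}$. So \eqref{lim} implies $\theta\theta'\ge((\theta+\theta')/2)^2$, which is false. Thus $\gamma_2$ is constant.

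Finally, suppose that the support of $\gamma_1$ contains two points $\theta<\theta'$, and fix $0<\varepsilon<(\theta'-\theta)/4$. Take $n=2$, $A=[-r-\varepsilon,-r]$ and $B=[r,r+\varepsilon]$. As $r\to\infty$, the left-hand side of \eqref{lim} is at least a positive constant times
$$
\exp\Bigl(-\bigl((r+\theta+2\varepsilon)^2+(r-\theta'+2\varepsilon)^2\bigr)/\gamma_2\Bigr),
$$
while the right-hand side is $O(r^2\exp(-2r^2/\gamma_2))$. This is a contradiction. Thus $\gamma_1$ is constant too, and the first two moments of $y^1$ show that $\gamma_1=0$ and $\gamma_2=\lim\sigma_N^2/N$.

We conclude that $(\lambda^n-m_N)/\sigma_N$ converges in distribution to $\zeta^n$ for every $n$, along the full sequence. In particular, the gaps of $\lambda^n$ are of order $\sqrt N$ in probability. For such a bottom row, only a vanishing proportion of the monotone triangles have a leaning entry. The conditional law of the rescaled rows above it therefore converges to the uniform measure on the polytope of real interlacing arrays with the limiting bottom row. This is also the conditional law of $\zeta^1,\ldots,\zeta^{n-1}$ given $\zeta^n$ \cite{Ba}. Hence the first $n$ rows converge jointly, and Theorem~\ref{main} is proved. \qed

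\section{Some further questions}

We close with three problems that the theorem leaves open.

\begin{enumerate}
\item We have not computed $m_N$ and $\sigma_N$. If the rescaled domains and boundary conditions converge, then $m_N/N$ and $\sigma_N^2/N$ should converge to the position of the tangency point of the arctic curve and to a constant determined by the curvature there. For domain wall boundary conditions, the limits are computed in \cite{GL}.

\item Our proof uses the two side walls of the cap, so it does not cover a side of a polygon that ends in a reflex corner. The conjecture in \cite{GN} also has Tracy--Widom parts, which we have not addressed.

\item Lemma~\ref{two} and Lemma~\ref{est} only need $g$ to be positive near $1$, and so they hold for all $\Delta$. For $\Delta>1$, both bounded fluctuations \cite{GL} and the GUE corners process \cite{Di,DR} occur. It would be interesting to characterize the bottom rows that lead to each behaviour.
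\end{enumerate}

\end{document}
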